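\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\n}{\mathbf{n}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Sharp area bounds over curved bases and polytopes]{Sharp area bounds for disks and spheres over curved bases and convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp upper bounds for the least area of essential disks and spheres in a manifold which maps with nonzero degree to $\D^2\times B$ or $\Sp^2\times B$, where $B$ is any closed Einstein manifold of nonnegative sectional curvature, and we determine the equality case. We also prove the sharp $2$-systolic inequality on $\Sp^2\times P$ for every convex polytope $P$; this was known for polygons. There is no restriction on the dimension and no spin assumption. The same method shows that Llarull's rigidity theorem for distance nonincreasing maps holds for all nonflat Einstein targets of nonnegative sectional curvature.
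\end{abstract}

\maketitle

\section{Introduction}

By the Gauss--Bonnet theorem, a $2$-sphere with scalar curvature at least $a>0$ has area at most $8\pi/a$. A central problem about scalar curvature is to find out how much of this bound survives in higher dimensions. The basic tool is the discovery of Schoen and Yau that a stable minimal hypersurface inherits a lower scalar curvature bound, so that one can descend to a surface through a chain of hypersurfaces \cite{SY}.

Let $\mathcal A_S(M,g)$ be the infimum of the areas of homotopically nontrivial $2$-spheres in $M$. Bray, Brendle and Neves \cite{BBN} proved that $\inf R_g\cdot\mathcal A_S\le8\pi$ on closed $3$-manifolds with $\pi_2\neq0$, and characterized equality. Zhu \cite{Z} did the same for manifolds of dimension at most $7$ with a map of nonzero degree to $\Sp^2\times T^m$. Bi and Zhu \cite{BZ} recently removed the dimension bound and replaced the torus by any enlargeable manifold. For related estimates under largeness assumptions see \cite{GZ,Ri}, and for the weaker stable systole see \cite{St}.

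Suppose now that $M$ has boundary, with mean curvature $H_g$ for the outward normal. Let $\mathcal F_M$ be the set of Lipschitz disks in $M$ bounded by a homotopically nontrivial loop of $\partial M$, and put
\[
\mathcal A(M,g)=\inf_{D\in\mathcal F_M}|D|_g,\qquad \mathcal L(M,g)=\inf_{D\in\mathcal F_M}|\partial D|_g .
\]
In dimension at least $4$, immersed disks give the same infima. For mean convex $3$-manifolds with $\mathcal F_M\ne\emptyset$, Ambrozio \cite{A} proved
\begin{equation}\label{eq:amb}
\tfrac12\inf R_g\cdot\mathcal A(M,g)+\inf H_g\cdot\mathcal L(M,g)\le2\pi .
\end{equation}
Barbosa and Conrado \cite{BC} extended \eqref{eq:amb} to mean convex manifolds of positive scalar curvature and dimension at most $7$ which map with nonzero degree to $\D^2\times T^m$. They obtained rigidity when the boundary is totally geodesic. They also pointed out that \eqref{eq:amb} fails for the product of a hemisphere with $\Sp^m$, $m\ge2$.

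A torus or an enlargeable manifold has arbitrarily large covers, so slicing along it costs no curvature. This leaves the following question: \emph{what is the sharp inequality when the base is positively curved, or is bounded by faces?} We show that for a curved base it is enough to subtract a multiple of the energy density of the map to the base.

A \emph{$\kappa$-base} will be a closed connected oriented Riemannian manifold $B^m$, $m\ge1$, with
\[
\sec_B\ge0,\qquad \Ric_B\le\kappa\, g_B .
\]
The unit sphere is an $(m-1)$-base and a flat torus is a $0$-base. Every symmetric space of compact type is a $1$-base when its Ricci tensor is used as the metric. We write $|dF|^2=\tr_gF^*g_B$.

\begin{theorem}\label{thm:disk}
Let $B^m$ be a $\kappa$-base, let $(M^{m+2},g)$ be compact, connected and oriented, and let $(F_0,F):(M,\partial M)\to(\D^2\times B,\partial\D^2\times B)$ be a smooth map of nonzero degree. Suppose that
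\[
a=\inf_M\,(R_g-\kappa|dF|^2),\qquad b=\inf_{\partial M}H_g
\]
are nonnegative and not both zero. Then $\mathcal F_M\neq\emptyset$ and
\begin{equation}\label{eq:disk}
\tfrac a2\,\mathcal A(M,g)+b\,\mathcal L(M,g)\le2\pi .
\end{equation}
If equality holds, then $\Ric_B=\kappa g_B$ and the universal cover of $M$ is a Riemannian product $\Sigma_0\times\widetilde B$. Here $\Sigma_0$ is a disk with Gaussian curvature $a/2$ and boundary geodesic curvature $b$, and the metric on $\widetilde B$ has the same Levi-Civita connection as $g_B$.
\end{theorem}

\begin{theorem}\label{thm:sphere}
Let $B^m$ be a $\kappa$-base, let $(M^{m+2},g)$ be closed, connected and oriented, and let $(F_0,F):M\to\Sp^2\times B$ be a smooth map of nonzero degree. If $a=\inf(R_g-\kappa|dF|^2)>0$, then
\begin{equation}\label{eq:sphere}
a\,\mathcal A_S(M,g)\le8\pi .
\end{equation}
In the case of equality the conclusion of Theorem \ref{thm:disk} holds, with $\Sigma_0$ a round sphere.
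\end{theorem}

When $\Ric_B=\kappa g_B$, the products $\Sigma_0\times B$ give equality. In particular, the example of Barbosa and Conrado is extremal for \eqref{eq:disk}. As another illustration, take a metric on $\Sp^2\times\Sp^m$ with $R_g\ge2+m(m-1)$ for which the projection to the unit $\Sp^m$ is $1$-Lipschitz. Then $\mathcal A_S\le4\pi$, and equality forces the standard product.

For a flat base with faces, the natural hypotheses are those of Gromov's dihedral extremality problem \cite{G1}; see \cite{Br,Li,WXY}. Wang and Xie \cite{WX} recently proved the following statement when $P$ is a polygon.

\begin{theorem}\label{thm:poly}
Let $P\subset\R^k$, $k\ge1$, be a compact convex polytope with nonempty interior. Let $g$ be a smooth metric on $\Sp^2\times P$ such that $R_g\ge a>0$, all faces of codimension one are weakly mean convex, and all dihedral angles are at most the corresponding Euclidean angles of $P$. Then for every $\eps>0$ there is a homologically nontrivial embedded $2$-sphere of area at most $8\pi/a+\eps$.
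\end{theorem}

The polytope need not be simple. We do not treat the equality case of Theorem \ref{thm:poly}.

Theorems \ref{thm:disk} and \ref{thm:sphere} come from a pointwise statement about the fibers of an arbitrary map. For a measure $\mu=e^{-f}dv_g$, let $S(g,\mu)=R_g+2\Delta f-|\nabla f|^2$ be Perelman's weighted scalar curvature \cite{P}. In dimension zero we set $S=0$.

\begin{theorem}\label{thm:fiber}
Let $(X^n,g,\mu)$ be closed and oriented, let $B^m$ be a $\kappa$-base with $0\le n-m\le6$, and let $F:X\to B$ be smooth. For every $\eps>0$, the real homology class of a regular fiber of $F$ contains a closed oriented submanifold $\Sigma$ carrying a metric $g_\Sigma\ge g|_\Sigma$ and a smooth positive measure $\mu_\Sigma$ such that
\[
S(g_\Sigma,\mu_\Sigma)\ge S(g,\mu)-\kappa|dF|^2-\eps\quad\text{on }\Sigma .
\]
\end{theorem}

Only the dimension of the fiber is restricted. The case $n=m$ has the following consequence.

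\begin{corollary}\label{cor:llarull}
Let $B^m$ be a closed connected oriented Einstein manifold with $\sec_B\ge0$ and $R_B>0$. If $(M^m,g)$ is closed, connected and oriented with $R_g\ge R_B$, then every smooth $1$-Lipschitz map $M\to B$ of nonzero degree is a Riemannian covering.
\end{corollary}

For the round sphere this is Llarull's theorem \cite{Ll} when $M$ is spin, and the spin assumption was recently removed in \cite{WWXZ}. Goette and Semmelmann \cite{GS} treated spin maps to targets with nonnegative curvature operator and nonzero Euler characteristic. Corollary \ref{cor:llarull} needs none of these three conditions. On the other hand, the spin theorems cover area nonincreasing maps, which our method does not reach.

The proofs have two ingredients. The first is a slicing by $\mu$-bubbles \cite{G2} driven by a vector-valued potential $h$. It produces exactly the term $|h|^2-2\|dh\|_1$ familiar from Callias-type Dirac operators (compare \cite{CZ}). To pass the singular sets we combine superharmonic weights, as in \cite{BZ,BW}, with the idea from \cite{O2} of pushing the remaining coordinates away from the value being sliced.

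The second ingredient makes $F$ arbitrarily contracting at the sharp price $\kappa|dF|^2$. It uses the graph deformations of \cite{O1,O2}. The graph identity, the tangent barrier, the telescoping trace and the repeated shortening passes appear in those papers, with nonsharp losses of curvature. Our addition is a correction which turns these deformations into a discrete harmonic map flow and gives the sharp constant for curved targets. Harmonic map flow was used for Llarull-type problems in \cite{LT}, and $R-\kappa|dF|^2$ is the basic quantity of the coupled flow in \cite{Mu}.

The paper is organized as follows. Section \ref{sec:slice} collects the geometric formulas and constructs the slicings. Section \ref{sec:contract} contracts the map to the base and proves Theorem \ref{thm:fiber}. The inequalities are proved in Section \ref{sec:ineq} and the rigidity statements in Section \ref{sec:rigid}.

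\section{Weighted slicings}\label{sec:slice}

\subsection{Definitions and an example}
On a weighted manifold $(X,g,\mu)$, with $\mu=e^{-f}dv_g$, we write $\dv$ for the divergence with respect to $\mu$. It does not depend on $g$. Put $\Delta_\mu=\dv\nabla$ and $\Ric_f=\Ric+\nabla^2f$. A submanifold receives the measure $e^{-f}$ times its volume measure. For $\rho>0$,
\begin{equation}\label{eq:weight}
S(g,\rho\mu)-S(g,\mu)=-\frac{2\Delta_\mu\rho}{\rho}+|\nabla\log\rho|^2=-\frac{4\Delta_\mu\sqrt\rho}{\sqrt\rho}.
\end{equation}
On a closed weighted surface, Gauss--Bonnet gives
\begin{equation}\label{eq:GB}
\int_\Sigma S\,dv_g\le4\pi\chi(\Sigma).
\end{equation}

Let $\|\cdot\|_1$ denote the sum of the singular values. For $h:X\to\R^k$ put
\[
E(h)=|h|^2-2\|dh\|_1 .
\]

\begin{definition}
Let $X$ be oriented and without boundary. A \emph{potential} is a smooth proper map $h:X\to\R^k$ with $\|dh\|_1\le|h|^2/100$ outside a compact set. We write $[h]$ for the real homology class of its regular fibers.

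The potential is \emph{regular} if $X$ is the interior of a compact weighted manifold $\bar X$ and $h=w/\varrho$, where $w$ and $\varrho$ are smooth on $\bar X$, $\varrho>0$ on $X$, and $\varrho=0$ and $0<|d\varrho|<|w|/100$ on $\partial\bar X$.
\end{definition}

\begin{example}
On $\Sigma\times\R^k$ with $\Sigma$ closed, take $f=|x|^2/2$ and $h=x$. Then $S=R_\Sigma+2k-|x|^2$ and $E(h)=|x|^2-2k$. So $S+E(h)$ is the scalar curvature of the fiber, and Proposition \ref{prop:slice} below is sharp.
\end{example}

\subsection{Geometric formulas}

\begin{lemma}\label{lem:field}
Given a vector field $Z$ and a compact set $K\subset X$, there is a measure $\mu'$ near $K$ with $S(g,\mu')\ge S(g,\mu)+2\dv Z-|Z|^2$.
\end{lemma}

\begin{proof}
The operator $-4\Delta_\mu-2\dv Z+|Z|^2$ has the nonnegative quadratic form $\int|2\nabla\psi+\psi Z|^2d\mu$. On each component of a compact smooth neighborhood of $K$, let $\psi$ be its first Dirichlet eigenfunction. Take $\mu'=\psi^2\mu$ and use \eqref{eq:weight}.
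\end{proof}

\begin{lemma}\label{lem:hyp}
Let $\Sigma$ be a hypersurface with unit normal $\nu$ and second fundamental form $A_\Sigma$. Suppose $H-\nu(f)=q$ for a function $q$ on $X$, and let
\[
J=-\Delta_{\mu_\Sigma}-|A_\Sigma|^2-\Ric_f(\nu,\nu)-\nu(q)
\]
be the Jacobi operator. If $\varphi>0$ and $J\varphi\ge0$, then
\[
S(g|_\Sigma,\varphi\mu_\Sigma)\ge S(g,\mu)+q^2+2\nu(q)+|\nabla\log\varphi|^2 .
\]
\end{lemma}

\begin{proof}
The Gauss equation and $\Delta f=\Delta_\Sigma f+\nabla^2f(\nu,\nu)+H\nu(f)$ give
\[
S(g|_\Sigma,\mu_\Sigma)=S(g,\mu)-2\Ric_f(\nu,\nu)-|A_\Sigma|^2+q^2 .
\]
Now apply \eqref{eq:weight} with $\rho=\varphi$.
\end{proof}

The next lemma is a version of results in \cite[Section 3]{O2}.

\begin{lemma}\label{lem:graph}
Let $X$ be closed and $s>0$. For $u\in C^\infty(X)$ put $W=(1+s|du|^2)^{1/2}$, $Y=\nabla u/W$, $\tau=\dv Y$ and $g'=g+s\,du^2$. Then $g'^{-1}=g^{-1}-s\,Y\otimes Y$ and
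\[
S(g',\mu)\ge S(g,\mu)+s\,(\tau^2+2Y(\tau)).
\]
Moreover, let $u_0\in C^\infty(X)$, and let $\Phi:(-r,r)\to\R$ be an increasing diffeomorphism with $\Phi(0)=0$. Then $\tau=\Phi(u-u_0)$ has a smooth solution $u$.
\end{lemma}

\begin{proof}
The graph of $\sqrt s\,u$ in $X\times\R$ has metric $g'$, measure $W\mu$, normal $(-\sqrt s\,Y,1/W)$ and weighted mean curvature $q=-\sqrt s\,\tau$. Vertical translation gives $J(1/W)=0$, so Lemma \ref{lem:hyp} yields the inequality.

For existence we use the continuity method with $tu_0$, $0\le t\le1$, in place of $u_0$. The linearization is invertible because $\Phi'>0$. At a maximum of $u-tu_0$ we have $du=t\,du_0$ and $\nabla^2u\le t\nabla^2u_0$, so $\Phi(u-tu_0)\le C$. The minimum is similar. Hence $u-tu_0$ stays in a compact subinterval of $(-r,r)$. At a maximum of $W$, the equation $J(1/W)=0$ gives
\[
C\ge Y(\tau)=\Phi'\,(|du|^2-t\langle du,du_0\rangle)/W,
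\]
which bounds $|du|$. The equation is then uniformly elliptic, and the standard estimates give all higher derivatives.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $g'^{-1}=g^{-1}-k$, where $k=\lambda\sum_jY_j\otimes Y_j$ for a function $\lambda>0$ and vector fields $Y_j$. Put $\tau_j=\dv Y_j$. Where $|k|\le\frac12$,
\begin{align*}
S(g',\mu)-S(g,\mu)=\sum_j\Big[&\lambda\tr(\nabla Y_j\circ\nabla Y_j)+\lambda\tau_j^2+2\lambda Y_j(\tau_j)+(\nabla_{Y_j}Y_j)(\lambda)\\
&+\tau_jY_j(\lambda)+\dv\big(Y_j(\lambda)Y_j\big)\Big]+O(|\nabla k|^2).
\end{align*}
The implied constant depends only on the dimension.
\end{lemma}

\begin{proof}
Write $\mu=e^{-\psi}dx$ in coordinates. Substituting $f=\psi+\log\sqrt{\det g}$ into the definition of $S$, we find
\[
S=-\partial_i\partial_lg^{il}+2\partial_i(g^{il}\partial_l\psi)-g^{il}\partial_i\psi\,\partial_l\psi+Q_g(\partial g).
\]
Here $Q_g$ is a quadratic form whose coefficients depend only on the matrix $g$. The first three terms are linear in $g^{-1}$. Replacing $g^{-1}$ by $-V\otimes V$ in them gives
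\[
\partial_iV^l\,\partial_lV^i+(\dv V)^2+2V(\dv V).
\]
At the center of normal coordinates for $g$ we have $Q_g(\partial g)=0$ and $Q_{g'}(\partial g')=O(|\nabla k|^2)$. Now take $V=\sqrt\lambda\,Y_j$, expand, and sum over $j$.
\end{proof}

\subsection{Existence of slicings}

\begin{proposition}\label{prop:slice}
Let $h:X^n\to\R^k$ be a potential, with $k\ge1$ and $0\le n-k\le6$, and let $Z$ be a vector field. For every $\eps>0$, the class $[h]$ contains a closed oriented submanifold $\Sigma$ with a measure $\mu'$ such that
\[
S(g|_\Sigma,\mu')\ge S(g,\mu)+2\dv Z-|Z|^2+E(h)-\eps\quad\text{on }\Sigma .
\]
\end{proposition}

We first show how to remove the ends and the singular set of a slice.

\begin{lemma}\label{lem:trunc}
Let $\Sigma^p\subset X$ be an oriented submanifold whose mean curvature is bounded on compact subsets of $X$. Suppose that $\mathcal S=\bar\Sigma\setminus\Sigma$ is closed, has Hausdorff dimension at most $p-7$, and is empty if $p\le6$. Let $y:X\to\R^l$, $l\ge\max(1,p-6)$, be smooth and proper on $\bar\Sigma$, with $\|dy|_\Sigma\|_1\le|y|^2/100$ where $|y|$ is large.

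Then for every $\eps>0$ there are a smooth function $\zeta\ge1$ on $\Sigma$ and a regular potential $\tilde y$ on the interior of a compact domain of $\Sigma$ such that
\begin{equation}\label{eq:trunc}
E(\tilde y)-\frac{\Delta_{\mu_\Sigma}\zeta}{\zeta}+\frac12|d\log\zeta|^2\ge E(y|_\Sigma)-3\eps .
\end{equation}
The zero set of $\tilde y$ is regular. It is the oriented fiber of $y|_\Sigma$ over a regular value outside $y(\mathcal S)$.
\end{lemma}

\begin{proof}
All derivatives are taken along $\Sigma$. The set $y(\mathcal S)$ has measure zero, so there is a small regular value $y_0\notin y(\mathcal S)$. Replace $y$ by $y-\chi(|y|)y_0$, where $\chi$ has compact support and equals $1$ on $[0,1]$. This changes $E(y)$ by less than $\eps$. We may therefore assume that $0$ is a regular value and that $|y|\ge2c_0>0$ on $\mathcal S$.

Fix $R\ge1+c_0$ such that $\|dy\|_1\le|y|^2/100$ on $\{|y|\ge R\}$. Fix $\Psi_0\ge2$ such that $16\|dy\|_1\le\Psi_0|y|^2$ on $\{|y|\ge c_0\}$. Put $K=4\|dy\|_1+\Psi_0|y|$.

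\emph{The weight.} We construct $\zeta$, equal to $1$ on $\{|y|\le c_0\}$, with
\begin{equation}\label{eq:zeta}
-\Delta_{\mu_\Sigma}\zeta\ge\Psi_0^4K\,(\zeta-1+|d\zeta|)-\eps .
\end{equation}
If $\mathcal S=\emptyset$, take $\zeta=1$. Otherwise put $\beta=p-\frac{13}2$ and $\alpha=\beta+4<p-2$. If $d$ is the ambient distance from a point of $\mathcal S$, then, locally uniformly in that point,
\[
-\Delta_{\mu_\Sigma}d^{-\alpha}\ge\alpha(p-2-\alpha)d^{-\alpha-2}-O(d^{-\alpha-1}).
\]
Write $\mathcal S$ as a union of compact sets $\mathcal S_j$, $j\ge1$, with a locally finite family of precompact neighborhoods in $\{|y|>c_0\}$. For $x\in\mathcal S_j$, cut off $d(\cdot,x)^{-\alpha}$ at a small radius depending only on $j$. The resulting functions satisfy
\[
-\Delta_{\mu_\Sigma}G_x\ge\Psi_0^4K(G_x+|dG_x|)-C_j .
\]
Since $\mathcal H^\beta(\mathcal S_j)=0$, there are small balls $B(x_i,r_i)$, centered in $\mathcal S_j$, which cover each point of $\mathcal S_j$ infinitely often and satisfy $C_j\sum r_i^\beta\le2^{-j}\eps$. Let $\zeta=1+\sum r_i^\beta G_{x_i}$, summed over all $i$ and $j$. The series converges smoothly on $\Sigma$ and satisfies \eqref{eq:zeta}. Also $\zeta\ge c\,r_i^{-4}$ on $B(x_i,2r_i)$.

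\emph{The cutoff.} The map $y^*=\zeta^{1/4}y$ is proper on $\Sigma$. We claim that the metric $(1+|y^*|)^2g$ on $\Sigma$ is complete. A path along which $|y|$ is unbounded has infinite length, because $|d\log|y||\le|y|$ on $\{|y|\ge R\}$. Any other divergent path of finite $g$-length converges to a point $x\in\mathcal S$. Whenever $x\in B(x_i,r_i)$, the final portion of $g$-length $r_i$ has new length bounded below by a fixed constant. Since this happens for arbitrarily small $r_i$, the total length is infinite.

So there is a smooth proper function $D\ge0$ on $\Sigma$ which vanishes on $\{|y^*|\le\Psi_0R\}$ and satisfies $|dD|\le|y^*|/200$. For a small generic $\eps_1>0$ put
\[
\theta=1-\eps_1e^D,\qquad\Psi=\zeta^{1/4}/\theta,\qquad\tilde y=y^*/\theta=\Psi y .
\]
Then $\tilde y$ is a regular potential on $\{\theta>0\}$, with the same oriented zero set as $y$.

\emph{The estimate.} We have $2|\tilde y||d\theta|/\theta\le\frac1{100}(1-\theta)|\tilde y|^2$ and $1-\theta\le1-\Psi^{-2}$. Hence
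\begin{equation}\label{eq:Ediff}
E(\tilde y)-E(y)\ge\tfrac12(\Psi^2-1)|y|^2-2(\Psi-1)\|dy\|_1-\tfrac12|\tilde y||d\log\zeta| .
\end{equation}
Suppose $\Psi\ge\Psi_0$. Then $|y|\ge c_0$. The first term on the right is at least $\frac38|\tilde y|^2$, and the two negative terms total at most $\frac14|\tilde y|^2+\frac12|d\log\zeta|^2$. With \eqref{eq:zeta} this gives \eqref{eq:trunc}.

Suppose $\Psi\le\Psi_0$. Then $\zeta\le\Psi_0^4$, so $-\Delta_{\mu_\Sigma}\zeta/\zeta\ge K(\zeta-1+|d\zeta|)-\eps$. This absorbs the last term of \eqref{eq:Ediff}. If $|y|\ge R$, the middle term is absorbed by the first. If $|y|\le R$, then $D=0$ and $\Psi-1\le2(\zeta-1)+2\eps_1$, so the middle term is at most $K(\zeta-1)+C\eps_1$ in absolute value. Taking $C\eps_1\le\eps$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slice}]
By Lemma \ref{lem:trunc} with $\Sigma=X$ and $\zeta=1$, followed by Lemma \ref{lem:field}, we may assume that $h=w/\varrho$ is regular and $Z=0$. We use induction on $k$. Write $h=(h_1,y)$.

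Let $t_i\to0$ be regular values of $w_1$ and of its restriction to $\partial\bar X$. Let $\Omega_i$ minimize
\[
\int_{X\cap\partial^*\Omega}e^{-f}+\int_{\Omega\cap\{\varrho\ge1/i\}}h_1\,d\mu
\]
among sets of finite perimeter that agree with $\{w_1<t_i\}$ on $\{\varrho<1/i\}$.

Let $x_0\in\partial\bar X$ with $w_1(x_0)>0$. In a chart put $\beta=\varrho+|x-x_0|^2$ and $\xi=\nabla\beta/|\nabla\beta|$. On a small cap $C=\{\beta<s\}$ we have $w_1\ge w_1(x_0)/2$ and $h_1>|\dv\xi|$. For large $i$, the set $\Omega_i\cap C$ stays away from $\partial\bar X$. By the divergence theorem, removing it raises the perimeter term by at most $\int_{\Omega_i\cap C}|\dv\xi|\,d\mu$. So $\Omega_i\cap C$ is null, by minimality. In the same way $\Omega_i$ contains a fixed cap around each boundary point where $w_1<0$.

A subsequence converges to a local minimizer $\Omega$ in $X$ with the same two properties. By the regularity theory for almost minimizing boundaries \cite{Ma,Mo}, $\partial\Omega$ is the union of a smooth hypersurface $\Sigma$ and a closed set $\mathcal S$ of dimension at most $n-8$, which is empty if $n\le7$. On $\Sigma$ we have $H-\nu(f)=-h_1$ and $J\ge0$. Thus there is $\varphi>0$ with $J\varphi\ge0$; on noncompact components this is \cite[Theorem 1]{FS}. Lemma \ref{lem:hyp} gives
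\begin{equation}\label{eq:step}
S(g|_\Sigma,\varphi\mu_\Sigma)\ge S(g,\mu)+h_1^2-2\nu(h_1)+|\nabla\log\varphi|^2 .
\end{equation}
If $k=1$, then $w_1\ne0$ on $\partial\bar X$. So $\Sigma$ is closed and lies in $[h]$, and we are done.

Let $k\ge2$. The set $\partial\Omega$ approaches $\partial\bar X$ only where $w_1=0$, so $|y|/|h|\to1$ along it. Hence Lemma \ref{lem:trunc} applies to $\Sigma$ and $y$. By \eqref{eq:weight}, multiplying $\varphi\mu_\Sigma$ by $\zeta^{1/2}$ changes $S$ by
\[
-\frac{\Delta_{\mu_\Sigma}\zeta}\zeta+\frac34|d\log\zeta|^2-\langle d\log\varphi,d\log\zeta\rangle .
\]
Also $\|dh\|_1\ge|\nu(h_1)|+\|dy|_\Sigma\|_1$. Together with \eqref{eq:trunc} and \eqref{eq:step}, this gives
\[
S(g|_\Sigma,\zeta^{1/2}\varphi\mu_\Sigma)+E(\tilde y)\ge S(g,\mu)+E(h)-3\eps .
\]

It remains to check that $[\tilde y]=[h]$ in $X$. Let $\alpha$ be a closed $(n-k)$-form on $X$, and let $\omega$ be a compactly supported top form on $\R^{k-1}$ with integral one. Let $\chi$ decrease from $1$ to $0$ on $[-1,1]$. The support of $y^*\omega$ approaches $\partial\bar X$ only where $w_1\ne0$. So $(1_\Omega-\chi(h_1))\,y^*\omega\wedge\alpha$ has compact support, and Stokes' theorem gives
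\[
\int_{\Sigma}y^*\omega\wedge\alpha=-\int_Xd\chi(h_1)\wedge y^*\omega\wedge\alpha=\langle[h],\alpha\rangle .
\]
If $\omega$ is supported near the regular value of Lemma \ref{lem:trunc}, the left side is $\langle[\tilde y],\alpha\rangle$. The induction hypothesis for $\tilde y$ completes the proof.
\end{proof}

\section{Contracting the map to the base}\label{sec:contract}

\begin{proposition}\label{prop:contract}
Let $(X^n,g,\mu)$ be closed, let $B$ be a $\kappa$-base, and let $F:X\to B$ be smooth. For every $\eps>0$ there are a metric $g'\ge g$, a measure $\mu'$ and a smooth map $F'$ homotopic to $F$ such that
\[
|dF'|_{g'}\le\eps,\qquad S(g',\mu')\ge S(g,\mu)-\kappa|dF|_g^2-\eps .
\]
\end{proposition}

The construction is a time discretization of the harmonic map flow coupled with $\partial_tg=\lambda F^*g_B$. The coefficient $\lambda$ starts close to $\kappa$ where $|dF|$ is moderate, and is large where $|dF|$ is large. In the second region crude estimates suffice. In the first we can expand in the time step, with errors independent of the geometry of $X$.

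\subsection{One sweep}
Embed $B$ isometrically in $\R^N$, with second fundamental form $\II$ and nearest point projection $\Pi$. For a linear map $L:\R^n\to T_bB$ put $T=\II(L\,\cdot,L\,\cdot)$. Let $\sigma_i$ be the eigenvalues of $LL^*$, and let $K_{il}\ge0$ be the sectional curvatures in an orthonormal eigenbasis. By the Gauss equation,
\begin{equation}\label{eq:curv}
|\tr T|^2-|T|^2=\sum_{i\ne l}K_{il}\sigma_i\sigma_l\le\sum_{i\ne l}K_{il}\sigma_i^2\le\kappa|L^*L|^2 .
\end{equation}
This is the only use of the curvature of $B$ in this section. Choose $C_0$ and $r_0$ so that $|\tr T|^2\le C_0|L^*L|^2$ for all $L$, and
\[
|D\Pi_z|_{\rm op}^2\le1+C_0\,d(z,B)\le4\quad\text{when }d(z,B)\le r_0 .
\]
Fix $\kappa'>\kappa$ and put
\[
\gamma=\frac{\pi\sqrt N}{2r_0},\quad\eta=\min\Big(\frac18,\frac{\kappa'-\kappa}{8C_0}\Big),\quad A=\max\Big(nC_0^2,\frac{4n\gamma^2}\eta,C_0+\kappa'\Big).
\]

Let $\delta>0$, and let $(g,\mu,F)$ be any triple with
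\begin{equation}\label{eq:lip}
|dF|_g^2\le\frac{8n}{A\delta}.
\end{equation}
Keep $\mu$ fixed and put $g_0=g$. Let $F_j$ be the coordinates of $F$. For $j=1,\dots,N$, use Lemma \ref{lem:graph} on $(X,g_{j-1},\mu)$, with $s=A\delta$, to solve
\[
\tau_j:=\dv Y_j=\frac{\tan\gamma(u_j-F_j)}{\gamma\delta},\qquad\text{and set}\quad g_j=g_{j-1}+A\delta\,du_j^2 .
\]
Here $Y_j$ and $W_j$ are computed in $g_{j-1}$. Write $u=(u_j)$, $\tau=(\tau_j)$ and $v=u-F$. Then $|v|<r_0$, so $F^+=\Pi\circ u$ is defined and homotopic to $F$. Also
\begin{equation}\label{eq:v}
|v|\le\delta|\tau|,\qquad|\delta\tau-v|\le\gamma\delta^2|\tau|^2 .
\end{equation}
The inverse metrics telescope: $g^{-1}-g_N^{-1}=A\delta\sum Y_j\otimes Y_j$. Taking the trace,
\begin{equation}\label{eq:ehat}
\hat e:=\sum_j|Y_j|_g^2=\frac{n-\tr(g_N^{-1}g)}{A\delta}=|du|^2_{g_N}.
\end{equation}
Therefore
\begin{equation}\label{eq:out}
|dF^+|^2_{g_N}\le(1+C_0|v|)\,\hat e\le4\hat e\le\frac{4n}{A\delta}.
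\end{equation}
Finally, $\delta\,d\tau_j=(1+\gamma^2\delta^2\tau_j^2)\,dv_j$ and $Y_j(v_j)\ge-\frac14|dF_j|^2_g\ge-2n/(A\delta)$. By the choice of $A$,
\begin{equation}\label{eq:barrier}
2\delta\,Y_j(\tau_j)\ge2Y_j(v_j)-\eta\delta\tau_j^2 .
\end{equation}

\begin{lemma}\label{lem:crude}
For every $\delta>0$ satisfying \eqref{eq:lip},
\[
S(g_N,\mu)-S(g,\mu)\ge A\big((1+C_0|v|)\hat e-|dF|_g^2\big)+\frac{A^2\delta}{2n}\hat e^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:graph}, \eqref{eq:v} and \eqref{eq:barrier}, the left side is at least $\frac A{2\delta}|v|^2+2A\sum Y_j(v_j)$. We have $A\delta\,Y_j(u_j)=W_j-W_j^{-1}\ge2\log W_j$. By \eqref{eq:ehat} and the inequality of arithmetic and geometric means,
\[
\sum_j2\log W_j=-\log\det(g_N^{-1}g)\ge-n\log\Big(1-\frac{A\delta\hat e}n\Big)\ge A\delta\hat e+\frac{(A\delta\hat e)^2}{2n}.
\]
Since $2\sum Y_j(F_j)\le\hat e+|dF|_g^2$, we obtain $2\sum Y_j(v_j)\ge\hat e-|dF|_g^2+A\delta\hat e^2/n$. It remains to note that $C_0|v|\hat e\le|v|^2/(2\delta)+A\delta\hat e^2/(2n)$.
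\end{proof}

\subsection{The corrected sweep}
Let $e_0$ be the maximum of $|dF|^2$ for the data of Proposition \ref{prop:contract}. Choose $s_0$ and a smooth convex function $\phi_0$ on $\R$ with
\[
\phi_0(s)=\kappa's\ \text{ for }s\le e_0,\qquad\phi_0'(s)=A\ \text{ for }s\ge s_0,\qquad s\phi_0''(s)\le\eta\kappa' .
\]
This is possible because $\int^\infty ds/s$ diverges. Put $\phi_t(s)=(1-t)\phi_0(s)+tAs$ for $0\le t\le1$.

\begin{lemma}\label{lem:sharp}
There are $c,C,\delta_0>0$, depending only on $n,B,\kappa',\phi_0$, with the following property. Let $\delta\le\delta_0$, let $\phi=\phi_t$, and let $(g,\mu,F)$ satisfy \eqref{eq:lip}. Then there are $g^+\ge g$ and $\mu^+$ such that $e^+=|dF^+|^2_{g^+}$ is at most $4n/(A\delta)$ and
\begin{equation}\label{eq:sharp}
S(g^+,\mu^+)-\phi(e^+)\ge S(g,\mu)-\phi(|dF|_g^2)+c\delta(e^+)^2-C\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Norms and covariant derivatives refer to $g$ unless indicated. Put $\lambda=\phi'(\hat e)\in[\kappa',A]$ and define
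\[
(g^+)^{-1}=g^{-1}-\delta\lambda\sum_jY_j\otimes Y_j,\qquad\text{so that }g\le g^+\le g_N .
\]
Let $p$ be the orthogonal projection of $\R^N$ onto $T_{F^+}B$. Put $\omega=(1-p)\,du$ and $T=\II(p\,du,p\,du)$. With $\mathbf e_j$ the standard basis of $\R^N$ and $\xi_l$ an orthonormal frame of $X$, let
\[
\Xi=\sum_{j,l}\big\langle\omega(\xi_l),\II(p\,\mathbf e_j,p\,du(\xi_l))\big\rangle\,Y_j .
\]
Let $\chi\in[0,1]$ be a fixed smooth function of $\hat e$, equal to $1$ for $\hat e\le s_0$ and to $0$ for $\hat e\ge s_0+1$. Define $\mu^+$ by applying Lemma \ref{lem:field} on $(X,g^+,\mu)$ to
\[
Z=-\frac\delta2\sum_jY_j(\lambda)Y_j-\delta\lambda\chi\,\Xi .
\]

\emph{Points where $\hat e>s_0+1$.} Near such a point $\lambda=A$, $g^+=g_N$ and $Z=0$. Since $\phi$ is convex and increasing with $\phi'(\hat e)=A=\max\phi'$, \eqref{eq:out} gives
\[
\phi(e^+)-\phi(|dF|^2)\le A\big((1+C_0|v|)\hat e-|dF|^2\big).
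\]
So both claims follow from Lemma \ref{lem:crude} and \eqref{eq:out}.

\emph{Points where $\hat e\le s_0+1$.} Put $e=|du|^2$, $G=\sum du_j^2$ and $\Lambda=1+|\nabla^2u|+|\tau|$. Since $\hat e\ge e/(1+A\delta e)$, we have $e\le2(s_0+1)$ for small $\delta$. Hence $e^+\le4e\le4n/(A\delta)$.

The vector $Y_j$ is a smooth $O(n)$-equivariant function of $\delta$ and $du$, equal to $\nabla u_j$ when $\delta=0$. Thus
\[
Y_j=\nabla u_j+O(\delta),\quad\nabla Y_j=\nabla^2u_j+O(\delta\Lambda),\quad\hat e=e+O(\delta),\quad d\hat e=de+O(\delta\Lambda).
\]
Here and below, constants depend only on $n,B,\kappa',\phi_0$. The weight never enters them, because we only take divergences of combinations of the $Y_j$. We write $\approx$, $\gtrsim$, $\lesssim$ for relations valid up to $O(\delta^2\Lambda^2+\delta\Lambda|dv|)$. For example, $|Z|^2_{g^+}\approx0$.

First we apply Lemma \ref{lem:linear}. Since $d\lambda=\phi''d\hat e$,
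\[
\sum_j(\nabla_{Y_j}Y_j)(\lambda)=\tfrac12\phi''|d\hat e|^2+O(\delta\Lambda^2),\qquad\Big|\sum_j\tau_jY_j(\lambda)\Big|\le\tfrac12\phi''\big(|d\hat e|^2+\hat e|\tau|^2\big).
\]
We have $\hat e\phi''\le\eta\lambda$ and $2\sum Y_j(v_j)\approx2\langle du,dv\rangle=e-|dF|^2+|dv|^2$. With \eqref{eq:barrier} we get
\begin{multline}\label{eq:one}
S(g^+,\mu)-S(g,\mu)-\delta\dv\sum_jY_j(\lambda)Y_j\\
\gtrsim\delta\lambda\big(|\nabla^2u|^2+(1-2\eta)|\tau|^2\big)+\lambda\big(e-|dF|^2+|dv|^2\big).
\end{multline}

Next, $dF$ is tangent to $B$ at $F$, and $|F^+-F|\le2|v|$. Hence $|\omega|\le C(|dv|+|v|)$. The normal part of $\nabla\omega$ is $(1-p)\nabla^2u-T+O(|v|)$. In $\dv(\lambda\chi\Xi)$, every term in which $\omega$ is not differentiated is $O(|\omega|\Lambda)$. So
\begin{equation}\label{eq:two}
\delta\dv(\lambda\chi\Xi)\approx\delta\lambda\chi\big(\langle\nabla^2u,T\rangle-|T|^2\big).
\end{equation}

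Finally, let $\nu=u-F^+=(1-p)v+O(|v|^2)$. Then $D\Pi_u=(1-\II^\nu)^{-1}p$, where $\II^\nu$ is the symmetric operator of the form $\langle\II,\nu\rangle$. Also $|du|_{g^+}^2=e-\delta\lambda|G|^2+O(\delta^2)$. Using \eqref{eq:v},
\[
e^+\lesssim e-\delta\lambda|G|^2+2\delta\langle\tau,\tr T\rangle .
\]
The right side differs from $\hat e$ by $O(\delta\Lambda)$. The function $\phi$ is increasing, with bounded first and second derivatives, and $\phi(|dF|^2)\ge\phi(\hat e)+\lambda(|dF|^2-\hat e)$ by convexity. Therefore
\begin{equation}\label{eq:three}
\phi(e^+)-\phi(|dF|^2)\lesssim\lambda\big(e-|dF|^2-\delta\lambda|G|^2+2\delta\langle\tau,\tr T\rangle\big).
\end{equation}

Combine \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:three}, and complete the squares. The increase of $S-\phi(|dF|^2)$ is then
\begin{multline*}
\gtrsim\lambda|dv|^2+\delta\lambda\Big(|\nabla^2u-\chi T|^2+|\tau-\tr T|^2-2\eta|\tau|^2\\
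+\chi|T|^2-|\tr T|^2+\lambda|G|^2\Big).
\end{multline*}
The last three terms sum to at least $(\kappa'-\kappa)|G|^2$. If $\chi=1$, this follows from \eqref{eq:curv} with $L=p\,du$. If $\chi<1$, it holds because $\lambda=A\ge C_0+\kappa'$. By the choice of $\eta$,
\[
2\eta|\tau|^2\le\tfrac12|\tau-\tr T|^2+\tfrac12(\kappa'-\kappa)|G|^2 .
\]
The error is at most $\kappa'|dv|^2+C\delta^2\Lambda^2$, and
\[
\Lambda^2\le C\big(1+|\nabla^2u-\chi T|^2+|\tau-\tr T|^2\big).
\]
So for small $\delta$ the increase is at least $\frac12\kappa'(\kappa'-\kappa)\delta|G|^2-C\delta^2$. Since $|G|^2\ge e^2/n$ and $e^+\le4e$, this proves \eqref{eq:sharp}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contract}]
Choose $\kappa'$ with $(\kappa'-\kappa)e_0\le\eps/2$, and put $\eps'=\eps/(4A)$. Take $\delta\le\delta_0$ so small that \eqref{eq:lip} holds, $C\delta\le c\eps'^2$ and $2c\delta\eps'\le A$. Then the last two terms of \eqref{eq:sharp} sum to at least $2c\delta\eps'e^+-2c\delta\eps'^2$.

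For $t'\ge t$ and $s\ge0$ we have $\phi_{t'}(s)-\phi_t(s)\le(t'-t)As$. So each application of Lemma \ref{lem:sharp} lets us raise $t$ by $2c\delta\eps'/A$, while $S-\phi_t(|dF|^2)$ drops by at most $2c\delta\eps'^2$. After finitely many steps $t=1$, and the total loss is at most $2A\eps'$. At that stage the function $S-A|dF|^2$ is bounded below by the original $S-\kappa|dF|^2-\eps$.

Now perform uncorrected sweeps, replacing $(g,F)$ by $(g_N,F^+)$, with steps $\delta,2\delta,4\delta,\dots$. By \eqref{eq:out}, each output satisfies \eqref{eq:lip} for the next step, and $|dF|\to0$ uniformly. By Lemma \ref{lem:crude} and \eqref{eq:out}, $S-A|dF|^2$ never decreases. Stop when $|dF|\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fiber}]
Take $g',\mu',F'$ from Proposition \ref{prop:contract}. Let $U\subset B$ be the unit ball of an oriented chart $x$, and put $\Theta=x/(1-|x|^2)$. Then $\Theta:U\to\R^m$ is a diffeomorphism with $|d\Theta|\le C(1+|\Theta|^2)$. On $F'^{-1}(U)$ the map $h=\Theta\circ F'$ is proper, and $\|dh\|_1\le C\eps(1+|h|^2)$ with respect to $g'$. For small $\eps$ it is a potential with $E(h)\ge-C\eps$, and $[h]$ is the class of a fiber of $F$. Apply Proposition \ref{prop:slice} with $Z=0$, and rename $\eps$.
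\end{proof}

\section{Proof of the inequalities}\label{sec:ineq}

\subsection{Curved bases}
For constants $a,b$ consider the quadratic form
\[
\mathcal Q_{g,F}(\psi)=\int_M\big(4|\nabla\psi|^2+(R_g-\kappa|dF|^2-a)\psi^2\big)+2\int_{\partial M}(H_g-b)\psi^2 .
\]
The following statement contains \eqref{eq:disk} and \eqref{eq:sphere}. Its extra generality will be used for rigidity.

\begin{proposition}\label{prop:spectral}
Let $M$ and $(F_0,F)$ be as in Theorem \ref{thm:disk} or Theorem \ref{thm:sphere}. Let $a,b\ge0$ be any constants, not both zero, with $b=0$ if $M$ is closed. If $\mathcal Q_{g,F}\ge0$, then \eqref{eq:disk}, respectively \eqref{eq:sphere}, holds with these constants.
\end{proposition}

\begin{proof}
Multiplying $(a,b)$ by a factor slightly less than $1$, we may assume that $\mathcal Q_{g,F}$ is coercive on $H^1(M)$.

Suppose $M$ is closed, and let $\psi>0$ be the first eigenfunction. By \eqref{eq:weight}, $S(g,\psi^2dv_g)-\kappa|dF|^2>a$. Theorem \ref{thm:fiber} gives a closed weighted surface with $S>a$ on which $F_0$ has nonzero degree. Let $\Sigma$ be a component on which the degree is nonzero. By \eqref{eq:GB}, it is a sphere with $a|\Sigma|_g\le8\pi$.

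Suppose $\partial M\ne\emptyset$, and write $g=dt^2+\gamma_t$ in a collar, where $t$ is the distance to $\partial M$. Let $\varphi$ be a smooth even convex function with $\varphi(t)=|t|$ for $|t|\ge\delta$ and $\varphi''\le C/\delta$. On the double $\hat M$, let $g_\delta$ be the doubled metric, changed to $dt^2+\gamma_{\varphi(t)}$ on $\{|t|\le\delta\}$. Likewise double $F$, and set $F_\delta(x,t)=F(x,\varphi(t))$ there. On this strip,
\[
R_{g_\delta}=2\varphi''H_g+O(1),\qquad|dF_\delta|=O(1).
\]
Since $\int_0^\delta\varphi''=1$, the trace inequality shows that on each half of $\hat M$ the quadratic form of
\[
-4\Delta+R_{g_\delta}-\kappa|dF_\delta|^2-a-2b\varphi''
\]
differs from $\mathcal Q_{g,F}$ by $o(1)\|\psi\|^2_{H^1}$ as $\delta\to0$. So this operator is positive for small $\delta$.

After a homotopy, $F_0(x,t)=(1-t)F_0(x,0)$ on a fixed collar, and the rest of $M$ maps into a smaller disk. Doubling gives $\hat F_0:\hat M\to\Sp^2$, and $(\hat F_0,F_\delta)$ has nonzero degree. As in the closed case, we find a sphere $\Sigma\subset\hat M$ on which $\hat F_0$ has nonzero degree and
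\[
\int_\Sigma(a+2b\varphi'')\,dv_{g_\delta}\le8\pi .
\]

By the coarea formula, some regular level $\Sigma\cap\{t=t_0\}$ with $|t_0|<\delta$ has length $\ell\le\frac12\int_\Sigma\varphi''$. This level is the preimage of a circle of latitude, so one of its components $\Gamma$ maps to that circle with nonzero degree. Hence the projection of $\Gamma$ to $\partial M$ is homotopically nontrivial. Let $D$ be the smaller of the two disks bounded by $\Gamma$ in $\Sigma$.

Shift $t$ by $-t_0$, cutting off the shift at a fixed distance, and then fold $\hat M$ onto $M$. This map is $(1+o(1))$-Lipschitz and takes $D$ to an element of $\mathcal F_M$. Therefore
\[
\tfrac a2\mathcal A+b\mathcal L\le(1+o(1))\,\tfrac14\big(a|\Sigma|+4b\ell\big)\le(1+o(1))\,2\pi .\qedhere
\]
\end{proof}

\subsection{Polytopes}
Let $M=\Sp^2\times P$, and extend $g$ to $X=\Sp^2\times\R^k$ so that it is a standard product outside a compact set. In this subsection $\mu=dv_g$. Assume that $0$ is interior to $P$, and write $P=\{\ell_i\le0\text{ for all }i\}$, with one affine function $\ell_i$ of unit gradient $\n_i$ for each facet. Let $M_i=M\cap\{\ell_i=0\}$, with outward $g$-unit normal $\nu_i$ and mean curvature $H_i$. The hypothesis on the angles says that
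\[
\langle\nu_i,\nu_j\rangle_g\le\langle\n_i,\n_j\rangle
\]
on faces $M_i\cap M_j$ of codimension two. Put $\n=x/|x|$ for $x\in\R^k\setminus\{0\}$, and fix $c>0$ with $\langle\n,\n_i\rangle\ge2c$ on $M_i$.

Nothing is assumed about pairs of facets that meet in higher codimension. The next lemma removes these intersections.

\begin{lemma}\label{lem:skeleton}
For every $\eps>0$ there are a closed set $K$, whose interior contains all faces of codimension at least three, a smooth vector field $Y$ near $M$, and a smooth function $\Psi\ge0$ defined near $M$ outside $K$, with the following properties.
\begin{enumerate}
\item $\Psi$ is defined and vanishes near $\Sp^2\times\{0\}$, $\Psi\to\infty$ at $K$, and $|d\Psi|=o(\Psi^2)$ as $\Psi\to\infty$.
\item $2\dv Y-|Y|^2+E(\Psi\n)\ge-\eps$ on $M\setminus K$.
\item $\langle Y,\nu_i\rangle\le c\Psi$ on $M_i\setminus K$.
\end{enumerate}
\end{lemma}

\begin{proof}
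Start with $K=\emptyset$, $Y=0$ and $\Psi=0$, and treat the faces of codimension at least three in order of increasing dimension. It suffices to lose at most $\eps$ in (2) at each step.

Let $\Gamma$ be the next face. Its boundary is already interior to $K$. Let $I=\{i:\Gamma\subset M_i\}$, let $r$ be the distance to $\{\ell_i=0\text{ for all }i\in I\}$, and let $V$ be the unit field in the direction of $-\nabla\sum_I\ell_i$. For $i\in I$ we have $d\ell_i(\nabla r)=\ell_i/r+O(r)$. On $M$, the function $-\sum_I\ell_i=\sum_I|\ell_i|$ is comparable to $r$. So on $M\setminus K$, for small $r$, only the facets $M_i$ with $i\in I$ occur, and
\[
\Delta r\ge\frac2r-C,\qquad\langle V,\nabla r\rangle\ge c_1,\qquad\langle\nabla r,\nu_i\rangle=O(r)\ \text{ on }M_i .
\]
We may take $0<c_1\le c/2$.

Let $\beta=\beta(\alpha)$ be smooth, with $0\le\beta'\le1$, equal to $\alpha$ for $\alpha\le1$ and to $2$ for large $\alpha$. For a function $\alpha(r)\ge0$, chosen below, we add
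\[
\frac\alpha r\ \text{ to }\Psi,\qquad Y_\Gamma=\frac\beta r(\nabla r-c_1V)\ \text{ to }Y .
\]
For small $r$ this preserves (3). Note that $|Y_\Gamma|\le\beta/r$ and that the previous $Y$ is bounded. So $r^2$ times the increase of the left side of (2) is at least
\[
2\beta(1+c_1^2)-\beta^2+\alpha^2-2\alpha-4r|\alpha'|-Cr\alpha .
\]
The first four terms equal $2c_1^2\beta+(\alpha-1)^2-(\beta-1)^2$. This is at least $2c_2(\alpha+\alpha^2)$ for some $c_2>0$. It is therefore enough that $\alpha$ be supported in a small range $r\le r_1$ and satisfy
\[
4r|\alpha'|\le c_2(\alpha+\alpha^2)+\eps r^2 .
\]
Take $\alpha=s/(1-s)^2$ with $s=(r_2/r)^q$ for $r>r_2$, and cut it off on $[r_1/2,r_1]$. Before the cutoff, $r|\alpha'|\le Cq(\alpha+\alpha^{3/2})$. So the inequality holds if $q$ is small and then $r_2\ll r_1$, and (1) holds as well. Add $\{r\le r_2\}$ to $K$. Since $\beta=2$ near $r=r_2$, the field $Y_\Gamma$ extends smoothly inside.
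\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Take $K,Y,\Psi$ from Lemma \ref{lem:skeleton}. We first make the boundary inequalities strict. Add to $Y$ a small multiple of the inward field $-x\cdot\partial_x$.

Outside the interior of $K$, the faces $M_i\cap M_j$ of codimension two are compact and pairwise disjoint. Near each of them add to $g$ a small positive multiple of $d\ell_i\otimes d\ell_j+d\ell_j\otimes d\ell_i$, with a cutoff. To first order this lowers $\langle\nu_i,\nu_j\rangle$ by a positive multiple of $1-\langle\nu_i,\nu_j\rangle^2$. After these arbitrarily small changes,
\begin{align}
R_g+2\dv Y-|Y|^2+E(\Psi\n)&>a-2\eps&&\text{on }M\setminus K,\label{eq:p1}\\
H_i-\langle Y,\nu_i\rangle+c\Psi&>0&&\text{on }M_i\setminus K,\label{eq:p2}\\
\langle\n_i,\n_j\rangle-\langle\nu_i,\nu_j\rangle&>0&&\text{on }M_i\cap M_j\setminus\operatorname{int}K,\ i\ne j .\label{eq:p3}
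\end{align}
Here we use that the left sides of \eqref{eq:p1} and \eqref{eq:p2} tend to $+\infty$ at $K$.

Let $d_i$ be the signed distance to $\{\ell_i=0\}$, positive outside. Extend $\nu_i=\nabla d_i$ and $H_i=\Delta d_i$. Let $\phi:(-\infty,\delta)\to[0,\infty)$ be smooth and nondecreasing, with $\phi(s)=0$ for $s\le0$ and $\phi(s)=(\delta-s)^{-2}$ near $\delta$. Put $\phi_i=\phi(d_i)$. On $U=\{d_i<\delta\text{ for all }i\}\setminus K$ define
\[
Z=Y+\sum_i\phi_i\nu_i,\qquad h=\Psi\n+\sum_i\phi_i\n_i .
\]
For small $\delta$, compactness shows that \eqref{eq:p1} holds on $U$. Likewise \eqref{eq:p2} and $\langle\n,\n_i\rangle\ge c$ hold where $\phi_i>0$, and \eqref{eq:p3} holds where $\phi_i\phi_j>0$.

We have $\|dh\|_1\le\|d(\Psi\n)\|_1+\sum\phi'(d_i)$, and the terms $\phi'(d_i)$ cancel against those in $\dv Z$. The terms $\phi_i^2$ cancel as well. Hence
\begin{align*}
R_g+2\dv Z-|Z|^2+E(h)\ge{}&a-2\eps+2\sum_i\phi_i\big(H_i-\langle Y,\nu_i\rangle+\Psi\langle\n,\n_i\rangle\big)\\
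&+\sum_{i\ne j}\phi_i\phi_j\big(\langle\n_i,\n_j\rangle-\langle\nu_i,\nu_j\rangle\big)\ \ge\ a-2\eps .
\end{align*}

Since $\langle h,\n\rangle\ge\Psi+c\sum\phi_i$, the map $h$ is proper and $\|dh\|_1=o(|h|^2)$ at infinity. So $h$ is a potential. For the same reason, the linear homotopy from $h$ to $(1+\Psi+\sum\phi_i)\,x$ is proper. Thus $[h]=\pm[\Sp^2\times\{0\}]$.

Proposition \ref{prop:slice} gives a closed weighted surface in this class with $S\ge a-3\eps$. By \eqref{eq:GB}, a homologically nontrivial component is a sphere of area at most $8\pi/(a-3\eps)$. The dilation $x\mapsto(1-C\delta)x$ moves it into $M$ and changes its area by a factor $1+O(\delta)$. Since $\eps$, $\delta$ and the change of $g$ are arbitrarily small, the theorem follows.
\end{proof}

\section{Proof of the rigidity}\label{sec:rigid}

\begin{proof}[The equality case of Theorems \ref{thm:disk} and \ref{thm:sphere}]
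In the closed case, omit the boundary terms. Let $\lambda(g',F')$ be the first eigenvalue of $\mathcal Q_{g',F'}$, with $a$ and $b$ fixed at their values for $(g,F)$. We claim that
\begin{equation}\label{eq:max}
\lambda(g',F')\le0\quad\text{whenever }g'\ge g\text{ and }F'\text{ is homotopic to }F .
\end{equation}
Otherwise Proposition \ref{prop:spectral} would apply to $g'$ with $(a,b)$ multiplied by a factor greater than $1$. Areas and lengths for $g'$ are at least those for $g$, so this would contradict equality.

By \eqref{eq:max} for $(g,F)$, we have $R_g-\kappa|dF|^2=a$ and $H_g=b$ everywhere. So $\lambda(g,F)=0$, and this eigenvalue is simple, with constant eigenfunction.

If $\kappa>0$, varying $F$ in \eqref{eq:max} shows that $F$ is a critical point of $\int|dF|^2$. Thus $F$ is harmonic and $dF(\nu)=0$ on $\partial M$. If $\kappa=0$, then $B$ is flat and $\mathcal Q_{g,F}$ does not depend on $F$. In that case we replace $F$ by a homotopic map with these two properties, obtained by solving a linear Neumann problem.

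Put $G=F^*g_B$, and let $A_{\partial M}$ be the second fundamental form of the boundary. For a symmetric tensor $k\ge0$, the first variation formulas for $R$ and $H$ give
\[
0\ge|M|\,\frac d{ds}\Big|_{s=0}\lambda(g+sk,F)=-\int_M\langle\Ric-\kappa G,k\rangle-\int_{\partial M}\langle A_{\partial M},k\rangle .
\]
Taking $k$ supported in the interior gives $\Ric\ge\kappa G$. Concentrating $k$ near the boundary gives $A_{\partial M}\ge0$. Since $\frac12\partial_\nu|dF|^2=-\langle A_{\partial M},G\rangle$, the Bochner formula and \eqref{eq:curv} yield
\[
0\ge-\int_{\partial M}\langle A_{\partial M},G\rangle\ge\int_M\big(|\nabla dF|^2+\langle\Ric-\kappa G,G\rangle\big).
\]
Hence $\nabla dF=0$.

The map $F$ is onto, because $(F_0,F)$ has nonzero degree. It has constant rank, so it is a submersion. The distributions $\ker dF$ and $(\ker dF)^\perp$ are parallel, and the second is tangent to $\partial M$. So $F$ is a fiber bundle with a flat connection whose parallel transport is isometric. Its pullback to $\widetilde B$ is a disjoint union of Riemannian products $\Sigma_0\times\widetilde B$, with $\Sigma_0$ a compact connected oriented surface. Since $F$ is affine, the metric of the second factor has the Levi-Civita connection of $g_B$.

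The Ricci tensor of that factor is $F^*\Ric_B\le\kappa G$. Together with $\Ric\ge\kappa G$, this gives $\Ric_B=\kappa g_B$. So the factor has scalar curvature $\kappa|dF|^2$, and $\Sigma_0$ has Gaussian curvature $a/2$ and boundary geodesic curvature $b$. By Gauss--Bonnet, $\Sigma_0$ is a disk if $\partial M\neq\emptyset$ and a sphere otherwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:llarull}]
Let $F$ be the map and put $\kappa=R_B/m$. Then $R_g-\kappa|dF|^2\ge\kappa(m-|dF|^2)\ge0$. Suppose that the left side is not identically zero. Then $-4\Delta+R_g-\kappa|dF|^2$ has positive first eigenvalue, so by \eqref{eq:weight} there is a measure with $S(g,\mu)>\kappa|dF|^2$. Theorem \ref{thm:fiber} now gives a nonempty finite set on which $S>0$, which is impossible. Hence $|dF|^2=m$. Being $1$-Lipschitz, $F$ is a local isometry, and therefore a Riemannian covering.
\end{proof}

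\begin{thebibliography}{99}

\bibitem{A} L. Ambrozio, \emph{Rigidity of area-minimizing free boundary surfaces in mean convex three-manifolds}, J. Geom. Anal. 25 (2015), 1001--1017.

\bibitem{BC} E. Barbosa and F. Conrado, \emph{Disks area-minimizing in mean convex Riemannian $n$-manifolds}, arXiv:2006.11788.

\bibitem{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BBN} H. Bray, S. Brendle and A. Neves, \emph{Rigidity of area-minimizing two-spheres in three-manifolds}, Comm. Anal. Geom. 18 (2010), 821--830.

\bibitem{Br} S. Brendle, \emph{Scalar curvature rigidity of convex polytopes}, Invent. Math. 235 (2024), 669--708.

\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{CZ} S. Cecchini and R. Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024), 1167--1212.

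\bibitem{FS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980), 199--211.

\bibitem{GS} S. Goette and U. Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. 16 (2002), 65--78.

\bibitem{G1} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014), 1109--1156.

\bibitem{G2} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem{GZ} M. Gromov and J. Zhu, \emph{Area and Gauss--Bonnet inequalities with scalar curvature}, Comment. Math. Helv. 99 (2024).

\bibitem{LT} M.-C. Lee and L.-F. Tam, \emph{Rigidity of Lipschitz map using harmonic map heat flow}, arXiv:2207.11017.

\bibitem{Li} C. Li, \emph{A polyhedron comparison theorem for $3$-manifolds with positive scalar curvature}, Invent. Math. 219 (2020), 1--37.

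\bibitem{Ll} M. Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. 310 (1998), 55--71.

\bibitem{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{Mo} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003), 5041--5052.

\bibitem{Mu} R. M\"uller, \emph{Ricci flow coupled with harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 101--142.

\bibitem{O1} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{An integral scalar curvature bound for real simplicial volume}, preprint, October 2026, github.com/openai/math.

\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

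\bibitem{Ri} T. Richard, \emph{On the $2$-systole of stretched enough positive scalar curvature metrics on $\Sp^2\times\Sp^2$}, SIGMA 16 (2020), 136.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979), 159--183.

\bibitem{St} D. Stryker, \emph{Stable $2$-systole bounds in positive scalar curvature}, arXiv:2604.22106.

\bibitem{WWXZ} G. Wang, J. Wang, Z. Xie and B. Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem{WX} J. Wang and Z. Xie, \emph{A $2$-systolic inequality for $\Sp^2\times P$}, arXiv:2608.15091.

\bibitem{WXY} J. Wang, Z. Xie and G. Yu, \emph{On Gromov's dihedral extremality and rigidity conjectures}, arXiv:2112.01510.

\bibitem{Z} J. Zhu, \emph{Rigidity of area-minimizing $2$-spheres in $n$-manifolds with positive scalar curvature}, Proc. Amer. Math. Soc. 148 (2020), 3479--3489.

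\end{thebibliography}

\end{document}
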